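\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{nosep,label=(\alph*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\kS}{\mathfrak S}
\newcommand{\kA}{\mathfrak A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dH}{\mathrm d_{\mathrm H}}
\newcommand{\W}{\mathrm W}
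\DeclareMathOperator{\Unif}{Unif}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}

\title{Random Cayley graphs of symmetric groups:\\ sharp bounds on typical distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\geq4$ and pick $d$ permutations of $n$ points at random. We show that almost every element of the group they generate has word length $(1+o(1))\ln(n!)/\ln(2d-1)$, which is the smallest value allowed by counting. Consequently, balls grow at the rate of the free group until they fill the Cayley graph, and the diameter is optimal up to a factor $2+o(1)$.
\end{abstract}

\renewcommand\abstractname{Résumé}
\begin{abstract}
Fixons $d\geq4$ et tirons au hasard $d$ permutations de $n$ points. Presque tout élément du groupe engendré est de longueur $(1+o(1))\ln(n!)/\ln(2d-1)$, ce qui est optimal. Le diamètre du graphe de Cayley est donc optimal à un facteur $2+o(1)$ près.
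\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

How many factors taken from a given set are needed to write a typical permutation? When the set is a conjugacy class, characters give very precise answers. This approach goes back to Diaconis and Shahshahani \cite{DS}. The bounds of Larsen and Shalev \cite{LS}, refined by Teyssier and Thévenin \cite{TT}, even decide which fixed-point free classes produce an almost uniform permutation with two factors.

Much less is known when the set has bounded size. The basic example consists of $d$ independent uniform permutations, where $d\geq 2$ is fixed. They generate $\kA_n$ or $\kS_n$ with high probability \cite{Dixon}. There are $O((2d-1)^L)$ reduced words of length at most $L$, so almost all elements have length at least
\begin{equation}\label{eq:moore}
(1-o(1))\frac{\ln n!}{\ln(2d-1)}.
\end{equation}
This is the Moore bound.

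\medskip

Upper bounds have come down in several stages. Babai and Hayes \cite{BH}, building on \cite{BBS}, proved that the diameter is polynomial in $n$. Schlage-Puchta \cite{SP} obtained $O(n^3\ln n)$, and Helfgott, Seress and Zuk \cite{HSZ} obtained $n^2(\ln n)^{O(1)}$. For $d\geq3$, Eberhard and Jezernik \cite[Appendix A]{EJ} obtained $O(n^2\ln n)$. To our knowledge these are the best bounds in the literature, also for typical elements, and they exceed \eqref{eq:moore} by a factor of order at least $n$. Breuillard and Lubotzky \cite{BL} record as open the question whether a bounded number of random generators gives diameter $O(\ln n!)$. Carefully chosen generators do, and even give expanders \cite{Kassabov}.

\medskip

Sharp results on typical distances are known in other settings. Lubetzky and Peres \cite{LP} showed that Ramanujan graphs attain the Moore bound for almost all pairs of vertices. Hermon and Olesker-Taylor \cite{HOT} treated random Cayley graphs of abelian groups. Sardari \cite{Sardari} predicted from numerical experiments that the Moore bound is attained by random Cayley graphs of $\mathrm{PSL}_2(\mathbb Z/q\mathbb Z)$. For arbitrary finite groups, Zhu \cite{Zhu} proved cutoff when the number of random generators is at least a large multiple of the logarithm of the order, and smaller than any power of the order.

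In this paper we prove that \eqref{eq:moore} is the truth for symmetric groups, for each fixed $d\geq4$.

\medskip

Throughout, $d\geq 4$ is fixed and the generators are $d$ independent uniform elements of $\kS_n$. The first four are called $a,b,c,f$. We denote by $G$ the group that they generate, by $|g|$ the word length of $g\in G$ (inverses are allowed), and by $B(L)$ the ball $\{g:|g|\leq L\}$. We set
\begin{equation}
T=\ln n!\sim n\ln n\qquad\text{and}\qquad h=\ln(2d-1).
\end{equation}
The Hamming distance between permutations, tuples or colorings is denoted by $\dH$. A $k$-tuple always consists of distinct points of $[n]$.

\subsection{Character bounds and expansion on tuples}

We use two results from representation theory. The first is the Larsen--Shalev bound, which we quote in the form given by \cite[Theorem 1.6 and Example 1.4 (c)]{TT}. Here $\ch^\lambda$ is an irreducible character of $\kS_n$ and $d_\lambda$ is its degree.

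\begin{theorem}[\cite{LS,TT}]\label{thm:char}
There is a universal constant $C$ such that, if $\sigma\in\kS_n$ has at most $F\geq1$ fixed points, then for every $\lambda$,
\begin{equation}
|\ch^\lambda(\sigma)|\leq d_\lambda^{\left(1+\frac C{\ln n}\right)\left(\frac12+\frac{\ln F}{2\ln n}\right)}.
\end{equation}
\end{theorem}

The second is a consequence of Cassidy's strong convergence theorem. We set $\alpha=1/21$.

\begin{theorem}[\cite{Cassidy}]\label{thm:cassidy}
With high probability, for every $k\leq n^\alpha$, the operator $\frac14(a+a^{-1}+b+b^{-1})$ has norm at most $9/10$ on the space of functions of mean zero on $k$-tuples.
\end{theorem}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Fix $d\geq4$ and $\varepsilon>0$. With probability tending to $1$ as $n\to\infty$, all but a proportion $\varepsilon$ of the elements $g\in G$ satisfy
\begin{equation}
(1-\varepsilon)\frac{\ln n!}{\ln(2d-1)}\leq|g|\leq(1+\varepsilon)\frac{\ln n!}{\ln(2d-1)}.
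\end{equation}
\end{theorem}

This answers the question on the diameter recalled above, and determines the growth of balls.

\begin{corollary}\label{cor:diam}
Fix $d\geq4$ and $\varepsilon>0$. With high probability:
\begin{enumerate}
\item the diameter of the Cayley graph is between $(1-\varepsilon)T/h$ and $(2+\varepsilon)T/h$;
\item $|B(L)|\geq(2d-1)^{(1-\varepsilon)L}$ for every integer $0\leq L\leq T/h$.
\end{enumerate}
\end{corollary}

We deduce Theorem \ref{thm:main} from two statements. The first says that words of optimal length put almost all the cards of a deck in the required place. The second says that the remaining cards can be corrected at negligible cost.

\begin{theorem}\label{thm:approx}
Fix $\varepsilon>0$. With high probability, the average of $\dH\big(g,B((1+\varepsilon)T/h)\big)$ over $g\in\kS_n$ is at most $\varepsilon n$.
\end{theorem}

\begin{theorem}\label{thm:small}
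For every $\delta>0$ there is $\kappa>0$ such that, for $n$ large and with probability at least $1-\delta$, every even permutation that moves at most $\kappa n$ points belongs to $B(\delta T)$.
\end{theorem}

Let us describe the main idea. Along a word of length of order $n\ln n$, the trajectory of a single card has far more steps than there are points, so the generators cannot be revealed step by step as in the usual proofs for short words. We compare the generators with a slightly perturbed copy instead. This yields random \emph{blocks} of length $\delta T$ whose entropy is almost $h\delta T$. We multiply a bounded number of blocks, and insert between them much shorter words which act as seeds of a randomness extractor. Each seed moves only a small part of the deck. The entropy of the blocks can therefore be transferred to the deck one part at a time, without disturbing the parts already treated and with almost no loss.

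\begin{remark}
Our proof does not cover $d=2$ and $d=3$, because $c$ and $f$ are used as separate sources of randomness, independent of $a$ and $b$. It does not determine the constant in Corollary \ref{cor:diam} (a). It also does not give cutoff for the simple random walk, since the words that we construct are not typical trajectories.
\end{remark}

\subsection{Structure of the paper}

Section \ref{s:prelim} gathers elementary tools, and uses Theorem \ref{thm:char} to find short words with small support.

In Section \ref{s:tuples} we show that a small proportion of the cards can be approximately mixed in a short time. We deduce Theorem \ref{thm:small} in Section \ref{s:small}.

Section \ref{s:extract} contains the extraction lemma. The seeds are built in Section \ref{s:cheap} and the blocks in Section \ref{s:blocks}.

Finally, in Section \ref{s:proof} we prove Theorems \ref{thm:approx} and \ref{thm:main} and Corollary \ref{cor:diam}.

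\section{Preliminaries}\label{s:prelim}

All statements are for $n$ large enough. Implied constants depend only on $d$, except that in Sections \ref{s:cheap} to \ref{s:proof} the terms $o(1)$, $O(1)$ and $O(n)$ may depend on the fixed parameters. Laws and entropies of random words are taken conditionally on the generators, unless we say otherwise.

\subsection{Information and transport}

For random variables with finitely many values, $\iota(X\mid Y)$ denotes $-\ln\P(X=x\mid Y=y)$ evaluated at $(x,y)=(X,Y)$. Its mean is the entropy $H(X\mid Y)$. Mutual information is denoted by $I$.

\begin{lemma}\label{lem:info}
Let $t\geq0$.
\begin{enumerate}
\item If each $q(\cdot\mid y)$ is a measure of mass at most $1$, then $\P\big(\iota(X\mid Y)>t-\ln q(X\mid Y)\big)\leq e^{-t}$.
\item If $X$ takes at most $N$ values for each value of $Y$, then $\P(\iota(X\mid Y)>\ln N+t)\leq e^{-t}$ and $\E(\ln N-\iota(X\mid Y))_+\leq\ln N-H(X\mid Y)+1$.
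\item We have $\P\big(\iota(X\mid Y,Z)>\iota(X\mid Y)+t\big)\leq e^{-t}$ and $\E\big(\iota(X\mid Y)-\iota(X\mid Y,Z)\big)_+\leq I(X;Z\mid Y)+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The variable $q(X\mid Y)e^{\iota(X\mid Y)}$ has mean at most $1$, so (a) is Markov's inequality. The tail bounds in (b) and (c) are special cases. Integrating them shows that the corresponding negative parts have mean at most $1$.
\end{proof}

We write $\cL(X)$ for the law of $X$ and $\W$ for the Wasserstein distance, that is, the least expected distance under a coupling. The underlying metric is $\dH$ unless we specify another one. We use two standard facts.

First, let $Y=(Y_1,\dots,Y_r)$ take values in a product of finite metric spaces, with the sum of the metrics. If $Y_1,\dots,Y_{j-1}$ are $\cF_j$-measurable for each $j$, then
\begin{equation}\label{eq:chain}
\W(\cL(Y),\Unif)\leq\sum_j\E\,\W(\cL(Y_j\mid\cF_j),\Unif).
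\end{equation}
Indeed, by convexity we may take $\cF_j=\sigma(Y_1,\dots,Y_{j-1})$, and we then couple one coordinate at a time, as in \cite{Marton}.

Second, let $\varphi$ be a $1$-Lipschitz function of a uniform $K$-tuple. Azuma's inequality gives (see \cite{Maurey})
\begin{equation}\label{eq:conc}
\P(\varphi\geq\E\varphi+t)\leq e^{-t^2/(8K)},
\end{equation}
and the same bound holds for the lower tail. This applies in particular to uniform permutations, subsets, and colorings with prescribed class sizes.

\subsection{Short words}

We always work on the event of Theorem \ref{thm:cassidy}. It has the following two consequences. For $k\leq n^\alpha$, any $k$-tuple is mapped to any other by a word in $a,b$ of length $O(k\ln n)$. Moreover, the simple random walk $v$ on $a^{\pm1},b^{\pm1}$, run for a suitable deterministic time $O(\ln n)$, maps any given $4$-tuple to any other with probability $(1+O(1/n))n^{-4}$. We call $v$ the \emph{mixing word}.

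The next lemma is the usual exposure argument, see for instance \cite{GHSSV}.

\begin{lemma}\label{lem:fix}
Let $w$ be a non-trivial reduced word of length at most $L$, and let $k(L+1)\leq n/2$. The probability, over the generators and an independent uniform $k$-tuple, that $w$ fixes the tuple is at most $(2k(L+1)^2/n)^k$.
\end{lemma}
\begin{proof}
Reveal the $k$ points in turn, each followed by its trajectory along $w$. Every newly revealed value is a point already seen with conditional probability at most $2k(L+1)/n$. If this never happens for a given point, then its trajectory only visits new points, since $w$ is reduced, and it cannot close up.
\end{proof}

\subsection{Words with few cycles and small support}

As in \cite{BH,HSZ}, we remove a long cycle by taking a power. The long cycle is found by a second moment computation with characters, as in \cite{SP,EJ}.

\begin{lemma}\label{lem:special}
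Let $n/\ln n\leq K\leq n/2$. With probability $1-O(1/\ln n)$, there is a word $z$ in $a,b,c$ of length $O(n\ln\ln n)$ which has at most $\ln^2n$ non-trivial cycles and satisfies $K-n/\ln^2n\leq|\supp z|\leq K$.
\end{lemma}
\begin{proof}
Let $\cC$ be the set of permutations that have a cycle of prime length $p\in(n-K,\,n-K+n/(2\ln^2n)]$ and at most $\ln^2n$ other cycles. Since $p>n/2$, for $\sigma\in\cC$ the permutation $\sigma^p$ has the required cycle structure. Given such a cycle, the rest of a uniform permutation is uniform. It has a uniform sign, and has more than $\ln^2 n$ cycles with probability $O(1/\ln n)$. By the prime number theorem with its classical error term, the density $\beta$ of $\cC$ therefore satisfies $1/\beta=O(\ln^3n)$, and $\langle\mathbf 1_\cC,\sgn\rangle=O(\beta/\ln n)$.

Take $\lceil\ln^5n\rceil$ distinct reduced words $u$ in $a,b$, of length $O(\ln\ln n)$. By Lemma \ref{lem:fix} and Markov's inequality, with probability $1-n^{-1/2+o(1)}$ all quotients $u^{-1}u'$ with $u\neq u'$ have at most $\sqrt n$ fixed points. Fix such $a,b$. The covariance of the events $\{cu\in\cC\}$ and $\{cu'\in\cC\}$ is
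\begin{equation}
\sum_{\lambda\neq[n]}\langle\mathbf 1_\cC,\ch^\lambda\rangle^2\,\frac{\ch^\lambda(u^{-1}u')}{d_\lambda}\leq O\Big(\frac{\beta^2}{\ln^2n}\Big)+\beta(n-1)^{-1/5},
\end{equation}
by Theorem \ref{thm:char} and Parseval's identity. By Chebyshev's inequality, some $cu$ belongs to $\cC$ with probability $1-O(1/\ln^2n)$. We take $z=(cu)^p$.
\end{proof}

\section{Approximate mixing of large tuples}\label{s:tuples}

In this section $a$ and $b$ are fixed, and we use the randomness of $c$.

\begin{proposition}\label{prop:tuples}
Let $n^\alpha\leq K\leq\theta^2n$ and $K^{-1/8}\leq\theta\leq1/2$. Let $N=\lceil K/\theta^3\rceil$, let $v_1,\dots,v_N$ be independent mixing words, and set $u=v_1cv_2c\cdots v_Nc$. Then $u$ has length $O(\theta^{-3}K\ln n)$, and for every $K$-tuple $\xi$,
\begin{equation}
\E_c\,\W(\cL(u\xi),\Unif)=O(\theta K).
\end{equation}
\end{proposition}

\begin{proof}
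Let $m=\lceil\theta^2n/K\rceil$. Write $c=\tau c_0$, where $c_0$ is uniform and $\tau$ is an independent uniform product of $m$ disjoint transpositions. We fix $c_0$ and set
\begin{equation}
g_i=v_1c_0v_2c_0\cdots v_i,\qquad\tau_i=g_i\tau g_i^{-1},\qquad\zeta=g_Nc_0\xi,\qquad\eta_i=\tau_1\cdots\tau_i\zeta.
\end{equation}
Then $u\xi=\eta_N$. Let $Z$ be the set of entries of $\zeta$ and let $\cF_i=\sigma(\zeta,v_1,\dots,v_i)$. Note that $\tau$ is independent of $\cF_N$.

\medskip\noindent\emph{An ideal chain.} Set $w=2m/(n(n-1))$ and $p=K(n-K)w\in[\theta^2,4\theta^2]$. Let $\Pi$ be the kernel on $K$-tuples which, with probability $p$, replaces a uniform coordinate by a uniform point outside the tuple. It preserves the uniform measure. Updating the same coordinate in two copies, with the same point when possible, gives for every law $\nu$
\begin{equation}
\W(\nu\Pi,\Unif)\leq(1-p/K)\W(\nu,\Unif)+pK/(n-K).
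\end{equation}
Let $\epsilon_i=\E\,\W\big(\cL(\eta_i\mid\cF_{i-1},\tau),\Pi(\eta_{i-1},\cdot)\big)$. By induction,
\begin{equation}\label{eq:ideal}
\E\,\W(\cL(\eta_N\mid\tau),\Unif)\leq Ke^{-pN/K}+\frac{K^2}{n-K}+\sum_i\epsilon_i=O(\theta K)+\sum_i\epsilon_i.
\end{equation}

\medskip\noindent\emph{The error in one step.} For $z\in Z$ and $y\notin Z$, let $\mu(z,y)$ be the probability, given $\cF_{i-1}$ and $\tau$, that $\tau_i$ exchanges $z$ and $y$. Let $Y=|Z\cap\supp\tau_i|=\dH(\eta_i,\eta_{i-1})$. If $Y=1$ and $\tau_i$ exchanges $z$ and $y$, then the coordinate corresponding to $z$ is replaced by $\tau_1\cdots\tau_{i-1}(y)$. As $y$ varies, this runs over the points outside $\eta_{i-1}$. Hence
\begin{equation}
\epsilon_i\leq\E\sum_{z,y}|\mu(z,y)-w|+2\,\E\, Y(Y-1).
\end{equation}
The last term is $O(p^2)$, since $\tau_i$ has the law of $\tau$ given $\cF_N$. Let $\Delta_i$ be the average over $(z,y)\in Z\times Z^c$ of the $\ell^1$ distance between $\cL(g_i^{-1}(z,y)\mid\cF_{i-1})$ and the uniform law on $2$-tuples. The number $\mu(z,y)$ is the mass that this conditional law gives to the $2m$ ordered pairs exchanged by $\tau$, and each of these pairs is uniform. Therefore
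\begin{equation}\label{eq:onestep}
\epsilon_i\leq p\,\E\Delta_i+O(p^2).
\end{equation}

\medskip\noindent\emph{The effect of conditioning on $\zeta$.} Let $s_i$ be the relative entropy of $\cL(v_i\mid\cF_{i-1})$ with respect to $\cL(v_i)$. Then
\begin{equation}
\sum_i\E s_i=I(v_1,\dots,v_N;\zeta)\leq K\ln n.
\end{equation}
Given $\cF_{i-1}$, we can write $\Delta_i=\E[F(v_i)\mid\cF_{i-1}]$, where $F$ is an average over $(z,y)$ of functions of $g_i^{-1}(z,y)$ which are bounded by $2$ and have mean zero under the uniform law. Keep $F$ fixed and evaluate it at an unconditioned mixing word $v$. The product of the terms attached to two disjoint pairs has mean $O(1/n)$, and two pairs intersect with probability $O(1/K)$. Thus $\E F(v)^2=O(1/K)$, and the event $A=\{|F|>K^{-1/4}\}$ has probability $O(K^{-1/2})$. The variational formula for relative entropy, applied to $\frac14(\ln K)\mathbf 1_A$, gives
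\begin{equation}
\tfrac14(\ln K)\,\P(v_i\in A\mid\cF_{i-1})\leq s_i+O(K^{-1/4}).
\end{equation}
Hence $\Delta_i=O(K^{-1/4}+s_i/\ln n)$. With \eqref{eq:onestep} we obtain
\begin{equation}
\sum_i\epsilon_i=O\big(Np(K^{-1/4}+p)+pK\big)=O(\theta K),
\end{equation}
and the result follows from \eqref{eq:ideal}.
\end{proof}

\section{Permutations with small support}\label{s:small}

The goal of this section is to prove Theorem \ref{thm:small}. We set $\gamma=\alpha/20$.

\subsection{Approximate transitivity}

Proposition \ref{prop:tuples} concerns one starting tuple and typical targets. The generator $f$ allows us to treat all tuples at once.

\begin{proposition}\label{prop:trans}
For every $\delta>0$ there is $\kappa>0$ such that the following holds with probability at least $1-\delta$. For every $\pi\in\kS_n$ and every set $Q$ of size $K\in[n^\alpha,\kappa n]$, some word of length $O((K/n)^\gamma T)$ agrees with $\pi$ at all but $O((K/n)^\gamma K)$ points of $Q$.
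\end{proposition}

\begin{proof}
Enlarging $Q$, we may assume that $K\leq2\kappa n$ is a power of $2$. Let $\theta=(K/n)^\gamma$ and $\xi=(1,\dots,K)$. Apply Proposition \ref{prop:tuples} with parameter $\theta^2$, and let $\mathcal R$ be the set of values of $u\xi$. The word $u$ has length $O(\theta^{-6}K\ln n)=O(\theta T)$. With probability $1-O(\theta)$, the mean distance from a uniform $K$-tuple to $\mathcal R$ is at most $\theta K$. The failure probabilities sum to $O(\kappa^\gamma)$. We fix $a,b,c$ such that the bound holds for every $K$.

Let $\sigma\in\Sym([K])$. By averaging, there is a tuple $\zeta$ with $\dH(\zeta,\mathcal R)+\dH(\zeta\circ\sigma,\mathcal R)\leq2\theta K$. The quotient of the two corresponding words agrees with $\sigma$ at all but $2\theta K$ points of $[K]$.

We next move an arbitrary $K$-set $Q$ close to $[K]$. Let $\psi(Q)$ be the least number of points of $Q$ missed by a tuple of $\mathcal R$. The mean of $\psi$ over $K$-sets is at most $\theta K$. Let $t=\lceil\theta^{-3}\rceil$. By a first moment argument we can choose, one after the other, values $v_1,\dots,v_t$ of the mixing word such that $v_iQ$ meets $U_i=\bigcup_{j<i}v_jQ$ in at most $2tK^2/n\leq\theta K$ points. Given $f|_{U_i}$, the set $f(v_iQ\setminus U_i)$ is uniform among the sets of its size that avoid $f(U_i)$. So $fv_iQ$ can be coupled with a uniform $K$-set which misses on average at most $\theta K+tK^2/n\leq2\theta K$ of its points. The conditional mean of $\psi(fv_iQ)$ is thus at most $3\theta K$. Applying \eqref{eq:conc} for $i=1,\dots,t$ gives
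\begin{equation}
\P_f\big(\psi(fv_iQ)>4\theta K\text{ for all }i\leq t\big)\leq e^{-t\theta^2K/8}\leq e^{-K/(8\theta)}.
\end{equation}
There are at most $(e\theta^{-1/\gamma})^K$ sets $Q$. If $\kappa$ is small, a union bound shows that with high probability, for every $K$ and $Q$, there is a word $w_Q$ of length $O(\theta T)$ with $|w_QQ\setminus[K]|\leq4\theta K$.

Now $w_{\pi Q}\pi w_Q^{-1}$ agrees with some $\sigma\in\Sym([K])$ on at least $(1-8\theta)K$ points of $[K]\cap w_QQ$. If $w$ approximates $\sigma$ as above, then $w_{\pi Q}^{-1}ww_Q$ agrees with $\pi$ at all but $10\theta K$ points of $Q$.
\end{proof}

\subsection{Supports of every order of magnitude}

The following argument is an entropic version of Bochert's construction of a $3$-cycle from a minimal base \cite{Bochert}. A set $J\subset\supp g$ is called \emph{$g$-independent} if $J\cap gJ=\emptyset$. There is always such a set of size at least $|\supp g|/3$.

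\begin{lemma}\label{lem:allscales}
With high probability, the conclusion of Proposition \ref{prop:trans} implies the following. For every $1\leq k\leq n/10$ there is a word $y$ of length $O(T/\ln^\gamma n)$ with $k\leq|\supp y|=O(k)$.
\end{lemma}

\begin{proof}
For $k\geq n/(100\ln n)$, apply Lemma \ref{lem:special} to the $O(\ln\ln n)$ values $K=2^in/\ln n\leq n/2$. Now let $k<n/(100\ln n)$. Let $z$ be the word obtained for $i=0$, with support $\Omega$ of size $K\sim n/\ln n$.

Every element of $\Sym(\Omega)$ agrees at $(1-o(1))K$ points of $\Omega$ with a word of length $O(T/\ln^\gamma n)$. These words therefore have $n^{(1-o(1))K}$ distinct restrictions to $\Omega$. Since $\binom nK=n^{o(K)}$, we can keep $n^{(1-o(1))K}$ of them, with distinct restrictions and a common image of $\Omega$. Let $w$ be uniform among these, and write $H(J)=H(w|_J)$ for $J\subset\Omega$. Then $H(J)\leq|J|\ln n$ and $H(\Omega)=(1-o(1))K\ln n$.

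A Hamming ball of radius $|J|/2$ in $[n]^J$ has at most $2^{|J|}n^{|J|/2}$ elements. This gives the following fact, for disjoint $J,J'\subset\Omega$ with $J\neq\emptyset$.
\begin{itemize}
\item[$(*)$] If $H(J\cup J')-H(J')\geq\frac34|J|\ln n$, then some quotient $w_1^{-1}w_2$ of two of our words preserves $\Omega$, fixes $J'$ pointwise, and moves at least half of the points of $J$.
\end{itemize}
Choose $\Delta\subset\Omega$ maximizing $H(\Delta)-\frac34|\Delta|\ln n$. Comparison with $\Omega$ gives $|\Delta|=(1-o(1))K$. By maximality, $(*)$ applies to $(J,\Delta\setminus J)$ for every non-empty $J\subset\Delta$.

Choose a $z$-independent set $J_0$ with $J_0\cup zJ_0\subset\Delta$ and $|J_0|\geq K/4$. Then $(*)$ also applies to $(J_0,\Omega\setminus J_0)$, and gives a word $g_0$. The commutator $g=g_0zg_0^{-1}z^{-1}$ is trivial outside $\Omega$. On $\Omega$ it is the product of two permutations supported in $J_0$ and $zJ_0$. Hence $\supp g\subset\Delta$ and $|\supp g|\geq K/4$.

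Finally choose a $g$-independent set $J$ of size $2k$, and let $g_1$ be given by $(*)$ for $(J,\Delta\setminus J)$. The supports of $g$ and $g_1$ meet only in $J$, so their commutator $y$ moves at most $3|J|=6k$ points. If $x\in J$ is moved by $g_1$, then $g_1g(x)=g(x)\neq gg_1(x)$. So $y$ moves at least $k$ points.
\end{proof}

\subsection{Proof of Theorem \ref{thm:small}}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We work on the events of Proposition \ref{prop:trans} (with $\delta/2$) and Lemma \ref{lem:allscales}, and decrease $\kappa$ as needed. Let $\sigma$ be even, with $k=|\supp\sigma|\leq\kappa n$. Take $y$ from Lemma \ref{lem:allscales} with $10k\leq|\supp y|=O(k)$.

Every permutation is a product of two involutions supported in its support. Adding a disjoint transposition to both if necessary, we write $\sigma$ as a product of two even involutions, each moving at most $k+2$ points. If $t$ is a product of $r$ disjoint transpositions inside a $y$-independent set, then $(tyt^{-1})y^{-1}$ is a product of $2r$ disjoint transpositions. It follows that $\sigma$ is a product of four conjugates $\pi_iy^{\pm1}\pi_i^{-1}$.

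Replace each $\pi_i$ by a word that approximates it on $\supp y$. If $|\supp y|\leq n^\alpha$, this can be done without error. Otherwise we use Proposition \ref{prop:trans}. We obtain an even permutation $\sigma'$ with
\begin{equation}
|\sigma'|=O\big((k/n)^\gamma T+T/\ln^\gamma n\big)\qquad\text{and}\qquad\frac{\dH(\sigma,\sigma')}n=O\big((k/n)^{1+\gamma}\big)\leq(k/n)^{1+\gamma/2}.
\end{equation}
We repeat this with $\sigma\sigma'^{-1}$. The process reaches the identity after $O(\ln\ln n)$ steps, and so
\begin{equation}
|\sigma|=O\Big(T\sum_{i\geq0}\kappa^{\gamma(1+\gamma/2)^i}\Big)+o(T).
\end{equation}
This is at most $\delta T$ if $\kappa$ is small.
\end{proof}

\section{An extraction lemma}\label{s:extract}

We interleave random permutations $x_1,\dots,x_M$, which may be dependent, with uniform \emph{seeds}. The next lemma gives a condition under which the product is close to uniform even when the seeds are known. It is an analogue of the leftover hash lemma \cite{ILL}, proved one card at a time as in \cite{MRS}.

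\begin{lemma}\label{lem:extract}
Let $x=(x_1,\dots,x_M)$ be a random element of $\kS_K^M$. Let $z$ and $\pi$ be uniform in $\kS_K^M$, each independent of $x$. Set $y=x_Mz_M\cdots x_1z_1$ and $O_t=(x_i\pi_i(t))_{i\leq M}$. Assume that
\begin{equation}
\frac1K\sum_{t=1}^K\P\Big(\iota(O_t\mid O_1,\dots,O_{t-1},\pi)<\tfrac32\ln K\Big)\leq\varepsilon.
\end{equation}
Then $\E\,\W(\cL(y\mid z),\Unif)\leq(5\sqrt\varepsilon+o(1))K$, where $o(1)$ depends only on $K$.
\end{lemma}

\begin{proof}
We may take $\pi_1=z_1$ and $\pi_i=z_ix_{i-1}\pi_{i-1}$, since these are independent and uniform given $x$. The \emph{trajectory} of the card $t$ is $(\pi_i(t),x_i\pi_i(t))_{i\leq M}$, and it ends at $y(t)$. Write $\iota_t$ for the information in the statement.

Fix $t<K$, set $K'=K-t+1$, and condition on the trajectories of the cards before $t$. This fixes $t-1$ values of each $x_i$ and each $z_i$. The variables $x$ and $z$ remain independent, and the $z_i$ are independent uniform bijections between the unused points. Given $z$, the observed trajectory of $t$ has probability $e^{-\iota_t}$. For each of the $K'$ available endpoints $j$, set
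\begin{equation}
p_z(j)=\P\big(y(t)=j,\ \iota_t\geq\tfrac32\ln K\mid z\big).
\end{equation}
We bound $\E\sum_jp_z(j)^2$ by running two independent copies $x,x'$ with the same seeds. The case where the two trajectories coincide contributes at most $K^{-3/2}$. Otherwise the trajectories must merge. Fix $x,x'$, and let $q_i$ be the proportion of unused points at which $x_i$ and $x_i'$ agree. Two equal positions remain equal through step $i$ with probability $q_i$, and two distinct positions become equal with probability $(1-q_i)/(K'-1)$. Summing over the last merging step, the contribution is at most
\begin{equation}
\frac1{K'-1}\sum_i(1-q_i)\prod_{i'>i}q_{i'}\leq\frac1{K'-1}.
\end{equation}
Let $\varepsilon_t$ be the conditional probability that $\iota_t<\frac32\ln K$. The Cauchy--Schwarz inequality gives
\begin{equation}
\E\Big(\sum_j\Big|p_z(j)-\frac1{K'}\Big|\Big)^2\leq K'\,\E\sum_jp_z(j)^2-2(1-\varepsilon_t)+1\leq2\varepsilon_t+K^{-1/2}+\frac1{K'-1}.
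\end{equation}
The sum on the left bounds the total variation distance between the conditional law of $y(t)$ and the uniform law on the available endpoints. The expectations of these distances thus add up to at most $(\sqrt{2\varepsilon}+o(1))K$.

Write $y=(1\ j_1)(2\ j_2)\cdots(K\ j_K)$ with $j_t\geq t$. Given $y(1),\dots,y(t-1)$, the value $j_t$ is a bijective function of $y(t)$. Changing one $j_t$ changes $y$ at no more than three points. We conclude by applying \eqref{eq:chain} to $(j_t)$ with the discrete metrics, conditionally on $z$.
\end{proof}

\section{Cheap permutations}\label{s:cheap}

\begin{definition}
Given the generators, a (possibly random) permutation $g$ is \emph{$\delta$-cheap} if $\E\,\dH(g,B(\delta T))\leq\delta n$.
\end{definition}

The distance $\dH$ is bi-invariant. So inverses of $\delta$-cheap permutations are $\delta$-cheap, and the product of a $\delta$-cheap and a $\delta'$-cheap permutation is $(\delta+\delta')$-cheap.

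Given an integer $R\geq4$, we set $K=2\lfloor n/(2R)\rfloor$ and $S_j=\{(j-1)K+1,\dots,jK\}$ for $j\leq R$. These sets are the \emph{cells}. They cover all but at most $2R$ points. A \emph{family} is a sequence of $R$ disjoint $K$-sets, and $\cS=(S_1,\dots,S_R)$.

\subsection{Moving colorings}

\begin{proposition}\label{prop:color}
Fix $\delta>0$. Let $\xi,\tilde\xi$ be colorings of $[n]$ with three colors and the same class sizes, such that $f$ is independent of $(a,b,c,\xi,\tilde\xi)$. With high probability, some $\delta$-cheap permutation maps $\xi$ to $\tilde\xi$.
\end{proposition}

\begin{proof}
By monotonicity in $\delta$, it is enough to obtain probability $1-\delta$. Let $\theta>0$ be small in terms of $\delta$.

We first construct a random word $v$ in $a,b,c$, of length at most $\delta T/5$, such that for some fixed $\beta>0$,
\begin{equation}\label{eq:spread}
\P(v\text{ agrees with }\pi\text{ at }\theta n\text{ points or more})\leq n^{-\beta n}\qquad\text{for all }\pi\in\kS_n.
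\end{equation}
Apply Proposition \ref{prop:tuples} to the cells, with a small enough parameter and then $R$ large. With probability at least $1-\delta/2$, the word $u$ can be coupled with uniform tuples $\zeta_1,\dots,\zeta_R$ so that $\sum_j\dH(u|_{S_j},\zeta_j)\leq\theta n/4$ with probability at least $1/2$. Let $v$ be $u$ conditioned on this event. If $v$ agrees with $\pi$ at $\theta n$ points, then some $\zeta_j$ agrees with $\pi|_{S_j}$ at $\theta K/2$ points or more. This has probability at most $2R\,2^K(n-K)^{-\theta K/2}$, which proves \eqref{eq:spread}.

The \emph{type} $\tau$ of a triple of colorings is the joint law of their colors at a uniform point. Let $H_\tau$ be the entropy of the first two colors given the third. We claim that if $x$ has at most $\theta n$ fixed points, then for every coloring $\xi^*$,
\begin{equation}\label{eq:shearer}
\#\{\chi:(\chi,x\chi,\xi^*)\text{ has type }\tau\}\leq3^{\theta n}e^{nH_\tau/2}.
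\end{equation}
Indeed, let $\chi$ be uniform in this set. The sets $\{i,x^{-1}i\}$, together with an extra singleton for each fixed point, cover each point twice. By Shearer's inequality, followed by concavity of entropy within each class of $\xi^*$,
\begin{equation}
2H(\chi)\leq\sum_iH\big(\chi(i),\chi(x^{-1}i)\big)+\theta n\ln3\leq nH_\tau+\theta n\ln3.
\end{equation}

Let $D$ be the number of colorings with the class sizes of $\xi$. Let $g=v_2fv_1f$ and $g'=v_2'fv_1'f$, with four independent copies of $v$. Fix these copies, assuming that $v_i$ and $v_i'$ agree at fewer than $\theta n$ points for $i=1,2$. We estimate $\P_f(g\xi=g'\xi)$. The coloring $\chi=v_1f\xi$ is uniform. Set $\chi'=v_1'f\xi$. By \eqref{eq:shearer}, the triple $(\chi,\chi',\xi)$ has type $\tau$ with probability at most $3^{\theta n}e^{nH_\tau/2}/D$. Given $f\xi$, the pair $(f\chi,f\chi')$ is then uniform among the $n^{-O(1)}e^{nH_\tau}$ pairs that have type $\tau$ together with $f\xi$. By \eqref{eq:shearer} again, at most $3^{\theta n}e^{nH_\tau/2}$ of these pairs give $g\xi=g'\xi$. Summing over the $n^{O(1)}$ types and using \eqref{eq:spread}, we get
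\begin{equation}
\E_f\,\P(g\xi=g'\xi)\leq n^{O(1)}3^{2\theta n}/D+2n^{-\beta n}\leq3^{3\theta n}/D.
\end{equation}
So with high probability $g\xi$ takes at least $3^{-4\theta n}D$ values. By \eqref{eq:conc}, all but $o(D)$ colorings are within distance $O(\sqrt\theta n)$ of such a value. The same holds for $\tilde\xi$. Hence there are values $g,\tilde g$ with $\dH(g\xi,\tilde g\tilde\xi)=O(\sqrt\theta n)$, and a permutation $\sigma$ moving $O(\sqrt\theta n)$ points maps $g\xi$ to $\tilde g\tilde\xi$. The permutation $\tilde g^{-1}\sigma g$ is $\delta$-cheap if $\theta$ is small.
\end{proof}

\begin{corollary}\label{cor:cycle}
Fix $\delta>0$ and $0<\beta\leq1/4$. Let $A,A'$ be disjoint sets, independent of the generators, with $|A|=|A'|=(\beta+o(1))n$. With high probability there is a $\delta$-cheap cycle with support $A\cup A'$ that exchanges $A$ and $A'$.
\end{corollary}
\begin{proof}
Lemma \ref{lem:special} gives a word in $a,b,c$ of length $o(T)$ which is within distance $o(n)$ of a cycle of length $2|A|$. Color this cycle alternately with two colors, and give the third color to the other points. Then conjugate it by the permutation of Proposition \ref{prop:color} that maps the first two classes to $A$ and $A'$.
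\end{proof}

\subsection{Sorting families}

\begin{lemma}\label{lem:sort}
Fix $R$ and $\delta>0$. With high probability we can assign to each family $\cQ=(Q_1,\dots,Q_R)$ a permutation $r(\cQ)$ such that:
\begin{enumerate}
\item $r(\cQ)$ maps $Q_j$ onto $S_j$, by a bijection that depends only on $Q_1,\dots,Q_j$;
\item if $\cQ$ is uniform, then $r(\cQ)$ is $\delta$-cheap.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $r(\cQ)=t_R\cdots t_1$, where the $t_j$ are defined inductively. Let $Q_j'=t_{j-1}\cdots t_1Q_j$. Among the permutations that exchange $Q_j'\setminus S_j$ with $S_j\setminus Q_j'$ and fix all other points, let $t_j$ be the closest to $B(\delta T/R)$, breaking ties by a fixed rule. Then $t_j$ fixes the earlier cells pointwise, which gives (a).

If $\cQ$ is uniform, then $Q_j'$ is a uniform $K$-subset of the complement of the earlier cells, whatever the generators are. For $j<R$, the ratio $|S_j\setminus Q_j'|/n$ converges in probability to a positive constant, and Corollary \ref{cor:cycle} applies. The permutation $t_R$ moves $O(1)$ points. Now (b) follows from Markov's inequality.
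\end{proof}

\subsection{Seeds}

A uniform permutation of a large set is not cheap. We only need seeds that are uniform on each cell separately, and the dependence between cells may be arbitrary.

\begin{proposition}\label{prop:seeds}
Fix $\delta>0$, and let $R$ be fixed and large enough. With probability at least $1-\delta$, for every $J\subset[R]$ there is a $\delta$-cheap random element of $\prod_{j\in J}\Sym(S_j)$ whose restriction to each $S_j$, $j\in J$, is uniform.
\end{proposition}

\begin{proof}
Let $\theta>0$ be small, and let $u$ be the word of Proposition \ref{prop:tuples} with parameter $\theta^2$. Its length is $O(\theta^{-6}T/R)$. Call a family $\cQ$ \emph{good} if $\sum_j\W(\cL(u|_{Q_j}),\Unif)\leq\theta n$. A family independent of $(a,b,c)$ is good with probability $1-O(\theta)$.

A uniform tuple coupled with $u|_{Q_j}$ is determined by $u|_{Q_j}$, the set of disagreements, and its values on that set. So a good family satisfies $\sum_jH(u|_{Q_j})\geq(1-\theta-o(1))n\ln n$. The family $u\cQ$ takes $e^{O(n)}$ values. Hence it has a value $\cQ^+$ for which
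\begin{equation}\label{eq:good}
\sum_jH(u|_{Q_j}\mid u\cQ=\cQ^+)\geq(1-2\theta)n\ln n.
\end{equation}

With probability $1-O(\theta)$, both $\cS$ and $f\cS^+$ are good, since the latter is uniform and independent of $(a,b,c)$. Let $u_1$ and $u_2$ be independent, with the conditional laws \eqref{eq:good} for these two families. Condition on $a,b,c$ and $f\cS^+$. The restriction of $f$ to $S_j^+$ is then a uniform bijection onto $fS_j^+$.

We apply Lemma \ref{lem:extract} with $M=2$ to the restriction of $u_2fu_1$ to $S_j$. The second seed is the restriction of $f$. The first seed can be omitted, since it does not affect the distance to the uniform law. By \eqref{eq:good} and Lemma \ref{lem:info} (b), the sum of $\E(2\ln K-\iota_t)_+$ over all cells and cards is $O(\theta n\ln n)$. So the hypothesis of the lemma holds with values of $\varepsilon$ whose average over the cells is $O(\theta)$. By Markov's inequality, with probability $1-O(\theta^{1/4})$, the restrictions of $u_2fu_1$ to the cells are at total $\W$-distance at most $\theta^{1/4}n$ from uniform bijections onto their images.

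These images are deterministic. Multiply $u_2fu_1$ on the left by the inverse of one of its values, and use an optimal coupling in each cell. We obtain a random element $v$ of $\prod_j\Sym(S_j)$ with uniform marginals. It is $\delta/4$-cheap if $\theta$ is small and $R$ is then large.

By Corollary \ref{cor:cycle}, with high probability each $S_j$ is the support of a $\delta/(4R)$-cheap cycle $\sigma_j$. The element $v\big(\prod_{j\in J}\sigma_j\big)v^{-1}$ is $3\delta/4$-cheap, and restricts to a uniform $K$-cycle on each $S_j$ with $j\in J$. Finally, a uniform $K$-cycle is at $\W$-distance $O(\ln K)$ from a uniform permutation, as one sees by merging the cycles of the latter at random.
\end{proof}

\section{Blocks of almost maximal entropy}\label{s:blocks}

This section is the source of the constant $h$. We need random words that have almost as much entropy as in the free group, and whose entropy can be read on a sparse random set of cards.

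\begin{proposition}\label{prop:blocks}
Fix $\varepsilon,\theta\in(0,1)$, and let $\delta>0$ be fixed and small enough. With probability at least $1-\varepsilon$, there is a random element $u$ of $B(\delta T)$ such that, for an independent uniform set $Q$ of size $\lfloor\theta n\rfloor$,
\begin{equation}
H(u|_Q\mid Q)\geq(1-\varepsilon)h\delta T.
\end{equation}
\end{proposition}

The idea is to compose $a$ with a short cycle. Each use of $a$ then leaves a mark on the cards that pass through this cycle. We choose the word so that enough marks survive to reconstruct it. In this section, probabilities and entropies include the randomness of the generators.

\subsection{Construction of the word}

Let $\eta>0$ be small and $r=\lceil1/\eta\rceil$. We choose, in this order, a large integer $k$, the number $\kappa=\eta/(r^2k)$, an integer $m$ with $(1-(\kappa\theta)^k)^m\leq\eta$, and a small $\delta$. Let $\ell=k\ln n/(4h)+O(1)$ be a multiple of $r+1$, and let $N=\lfloor\delta T/((1+\eta)\ell)\rfloor=O(\delta n)$.

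Denote by $X$ the tuple of generators. Let $E_1,\dots,E_r$ be disjoint $k$-tuples, chosen uniformly and independently of $X$, and let $E$ denote the whole collection. Let $\tau_j$ be the cycle on $E_j$, and let $X_j$ be obtained from $X$ by replacing $a$ with $a\tau_j$. Each $X_j$ has the law of $X$. With high probability the following hold.
\begin{enumerate}
\item Theorem \ref{thm:cassidy} holds for the pair $(b,c)$.
\item The points $a^{-i}x$, for $x\in E$ and $0\leq i<m$, are distinct.
\item No non-trivial reduced word in $X$ of length at most $3\ell$ fixes one of the tuples $E_j$.
\end{enumerate}
Here (b) and (c) follow from Lemma \ref{lem:fix} and the independence of $E$ and $X$. For (c), note that there are $n^{3k/4+o(1)}$ words.

We apply letters of $X$ one after the other to a deck in which the card $x$ starts at position $x$. A card is \emph{touched} when it lies in $E$ just before a letter $a$ or just after a letter $a^{-1}$. Let $P$ contain each card independently with probability $\kappa$. Its cards are called \emph{protected}. Let $\mathcal V$ be the set of reduced words of length $r$ that neither begin nor end with $b^{\pm1}$, so that $\ln|\mathcal V|\geq(r-2)h$.

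The random word $w$ consists of $N$ \emph{periods}, each with three stages.
\begin{enumerate}[label=(\roman*)]
\item Repeat $\ell/(r+1)$ times: draw a uniform element of $\mathcal V$, apply it if it touches no protected card, and then apply $b$ in any case.
\item Apply a mixing word in $b,c$.
\item Apply $a^m$.
\end{enumerate}
We regard the division into periods and stages as part of $w$. If $k$ is large, a period has length at most $(1+\eta)\ell$, so $w$ has length at most $\delta T$. The word produced by stage (i) is reduced, and it determines the outcome of each repetition.

An element of $\mathcal V$ is accepted from a configuration if and only if its inverse is accepted from the resulting configuration. The accept-or-reject step is therefore a symmetric kernel on the set of positions of the protected cards, and it preserves their number. All other steps apply permutations independent of this set. So, given $X$ and $E$, after every step each position carries a protected card independently with probability $\kappa$.

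In particular a draw is rejected with probability at most $\kappa r^2k=\eta$. Given the past, the entropy of a repetition is at least $\ln|\mathcal V|$ times the probability of acceptance. Hence
\begin{equation}\label{eq:Hw}
H(w\mid X,E,P)\geq N\frac\ell{r+1}(1-\eta)(r-2)h\geq(1-O(\eta))h\delta T.
\end{equation}

\subsection{Proof of Proposition \ref{prop:blocks}}

\begin{proof}[Proof of Proposition \ref{prop:blocks}]
Let $Q$ be independent of everything above. A \emph{$j$-record} is a tuple of $k$ cards of $P\cap Q$ which occupies $E_j$ just before a letter of stage (iii), and whose cards are touched at no other time.

\medskip\noindent\emph{Most periods contain a record.} Fix a period and $j$. By (b), the $m$ tuples that occupy $E_j$ during stage (iii) are disjoint. So one of them lies in $P\cap Q$ with probability at least $1-\eta-o(1)$. Protected cards are touched only in stage (iii), and at most once per period. For two distinct periods, the mixing word of the later one shows that their stages (iii) touch a common card with probability at most $2(mrk)^2/n$. If $\delta$ is small, then $2N(mrk)^2/n\leq\eta$. So the period contains a $j$-record with probability at least $1-3\eta$.

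\medskip\noindent\emph{Records determine the word.} Let $A_j\subset Q$ be the set of cards in $j$-records. Let $U$ and $U_j$ be the values of $w$ at $X$ and $X_j$. Moving the occurrences of $\tau_j^{\pm1}$ to the right gives $U_j=U\rho_j$, where $\rho_j$ is a product of cycles, one for each letter $a^{\pm1}$, supported on the cards touched in $E_j$ by that letter. Consequently:
\begin{itemize}
\item each $j$-record is a cycle of $\rho_j$;
\item $U_j$ and $U$ agree on $A_i$ for $i\neq j$.
\end{itemize}
Let $\cG=\sigma(X,E,P,Q,A_1,\dots,A_r)$. Suppose that we know $\cG$, $\rho_j|_{A_j}$ and all periods before a given one, and that this period contains a $j$-record. Specify its mixing word $v$, the number $i<m$ of letters of stage (iii) before the record, and the first card of the record. This takes entropy $O(\ln n)\leq\eta\ell$, if $k$ is large. The cycle of $\rho_j$ gives the whole record, and thus its tuple of positions $\zeta$ at the start of the period. The word $\varphi$ of stage (i) satisfies $a^iv\varphi(\zeta)=E_j$. By (c), this determines $\varphi$.

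A period without a record can be specified with entropy $O(\ell)$. We conclude that $H(w\mid\cG,\rho_j|_{A_j})=O(\eta\delta T)$. The sets $A_i$ have total entropy $O(n)$, so \eqref{eq:Hw} gives
\begin{equation}\label{eq:Hrho}
H(\rho_j|_{A_j}\mid\cG)\geq(1-O(\eta))h\delta T.
\end{equation}

\medskip\noindent\emph{Removing the unperturbed word.} The restriction $\rho_j|_{A_j}$ is determined by $U_j|_{A_j}$ and $U|_{A_j}$. Moreover, given $\cG$, the restriction $U_j|_Q$ determines $U$ on $A_1\cup\dots\cup A_{j-1}$. Therefore
\begin{equation}
H(\rho_j|_{A_j}\mid\cG)\leq H(U_j|_Q\mid\cG)+H\big(U|_{A_j}\mid\cG,U|_{A_1\cup\dots\cup A_{j-1}}\big).
\end{equation}
Summed over $j$, the last terms give at most $H(U\mid X)\leq h\delta T+O(1)$. Since $r\geq1/\eta$, it follows from \eqref{eq:Hrho} that for some $j$,
\begin{equation}\label{eq:Uj}
H(U_j|_Q\mid X,E,P,Q)\geq(1-O(\eta))h\delta T.
\end{equation}

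Let $\Phi(X)$ be the maximum of $H(u|_Q\mid Q)$ over all laws of $u$ on the ball of radius $\delta T$ for the generators $X$. Given $(X,E,P)$, the element $U_j$ lies in this ball for $X_j$, and is independent of $Q$. So \eqref{eq:Uj} gives $\E\Phi(X)=\E\Phi(X_j)\geq(1-O(\eta))h\delta T$. On the other hand $\Phi\leq h\delta T+O(1)$. Markov's inequality concludes the proof, taking $\eta$ to be a small multiple of $\varepsilon^2$.
\end{proof}

\section{Typical distances}\label{s:proof}

\subsection{Proof of Theorem \ref{thm:approx}}

We treat the cells in batches, and all cells of a batch share their seeds. Reusing a seed in this way is a standard device for block sources \cite{CG,NZ}. Here it makes the total cost of the seeds negligible.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $0<\eta<1/10$ and $\theta=\eta^2$. Apply Proposition \ref{prop:blocks} with both parameters equal to $\eta^2$, and with some $\delta\leq\eta/h$. Set
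\begin{equation}
M=\Big\lceil\frac{1+6\eta}{h\delta}\Big\rceil,\qquad D=\lceil M/\eta\rceil,\qquad\delta'=\frac\eta{DM}.
\end{equation}
Let $R$ be a large multiple of $D$, and divide the cells into $D$ \emph{batches} of $R/D$ consecutive cells. With probability $1-O(\eta)$, the conclusion of Proposition \ref{prop:blocks} holds, as do those of Lemma \ref{lem:sort} and Proposition \ref{prop:seeds} with parameter $\delta'$. We fix such generators.

Take the following independent variables: blocks $u_1,\dots,u_M$, uniform permutations $\pi_1,\dots,\pi_M$, and for each $i\leq M$ and each batch, a seed for that batch. Let $z_i$ be the product of the $D$ seeds of index $i$. Set
\begin{equation}
\cQ_i=\pi_i\cS,\qquad x_i=r(u_i\cQ_i)\,u_i\,r(\cQ_i)^{-1},\qquad y=x_Mz_M\cdots x_1z_1.
\end{equation}
Each $x_i$ preserves each cell, and so does $y$. We claim that
\begin{equation}\label{eq:claim}
\W(\cL(y),\Unif_Y)=O(\sqrt\eta\,n),
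\end{equation}
where $Y$ is the group of all permutations that preserve each cell.

Assume \eqref{eq:claim}, and let $\cQ_0$ be an independent uniform family. Then $g=r(\cQ_0)^{-1}y$ is at $\W$-distance $O(\sqrt\eta n)$ from the uniform law on $\kS_n$. It is a product of $M$ blocks, of total length at most $(1+7\eta)T/h$, and of $DM+2M+1$ factors which are $\delta'$-cheap. Here we use that each $u_i\cQ_i$ is a uniform family. So the mean distance from a uniform permutation to $B((1+O(\eta))T/h)$ is $O(\sqrt\eta n)$. As $\eta$ is arbitrary, the theorem follows. It remains to prove \eqref{eq:claim}.

\medskip\noindent\emph{Step 1: the blocks are not exhausted.} Write $u=(u_1,\dots,u_M)$ and $O_t=(u_i\pi_i(t))_{i\leq M}$. Fix $t\leq(1-\theta)n$. Let $\cE$ be generated by the $\pi_i$ and the seeds of the batches before that of $t$. Let $\Sigma_t$ consist of the restriction of $y$ to these earlier batches, and of the $O_s$ for $s<t$ in the batch of $t$. Then $\Sigma_t$ takes values in a set of size
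\begin{equation}\label{eq:states}
N_*\leq n!\,n^{Mn/D}\leq e^{(1+2\eta)T}.
\end{equation}
By Lemma \ref{lem:sort} (a), $\Sigma_t$ depends on the $\pi_i$ only through their restrictions to $[t-1]$. The same is therefore true of
\begin{equation}
\Lambda_i(p)=\iota\big(u_i(p)\mid u_1,\dots,u_{i-1},\Sigma_t,\cE\big),\qquad p\in[n].
\end{equation}

Let $V_i=\pi_i(\{t,\dots,t+\lfloor\theta n\rfloor-1\})$, which is a uniform set independent of $u$. By Proposition \ref{prop:blocks}, Lemma \ref{lem:info} (b) and Markov's inequality, with probability $1-O(\eta)$,
\begin{equation}\label{eq:visible}
\sum_i\iota(u_i|_{V_i}\mid V_i)\geq(1-\eta)Mh\delta T\geq(1+4\eta)T.
\end{equation}
Given $\cE$, define a measure $q$ on the values of $u$ by the following procedure. Choose a uniform candidate for $\Sigma_t$ among the $N_*$ possibilities. For $i=1,\dots,M$, draw the values $u_i(p)$, $p\in V_i$, independently from the conditional laws that define $\Lambda_i(p)$, and complete $u_i$ according to its original law given $u_i|_{V_i}$. Abort if a conditional law is undefined. Then $q$ has mass at most $1$, and
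\begin{equation}
-\ln q(u)\leq\ln N_*+\sum_i\sum_{p\in V_i}\Lambda_i(p)+\iota(u)-\sum_i\iota(u_i|_{V_i}\mid V_i).
\end{equation}
By Lemma \ref{lem:info} (a), \eqref{eq:states} and \eqref{eq:visible}, the double sum is at least $2\eta T-n$ with probability $1-O(\eta)$. By Lemma \ref{lem:info} (b), truncating its terms at $2\ln n$ lowers it by $O(1)$ on average. So with probability $1-O(\eta)$,
\begin{equation}\label{eq:mean}
\sum_i\frac1{|V_i|}\sum_{p\in V_i}\min(\Lambda_i(p),2\ln n)\geq\frac{\ln n}\eta.
\end{equation}

\medskip\noindent\emph{Step 2: most cards collect enough information.} Condition on $u$, the earlier seeds, the restrictions $\pi_i|_{[t-1]}$ and the sets $V_i$. This fixes the functions $\Lambda_i$, and the points $\pi_i(t)$ are independent and uniform in the $V_i$. The sum $\sum_i\min(\Lambda_i(\pi_i(t)),2\ln n)$ has the mean in \eqref{eq:mean}, and its variance is at most $2\ln n$ times its mean. By Chebyshev's inequality, it is at least $4\ln n$ with probability $1-O(\eta)$.

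Expand $\iota(O_t\mid\Sigma_t,\cE)$ by the chain rule over $i$. The $i$-th term involves less conditioning than $\Lambda_i(\pi_i(t))$. By Lemma \ref{lem:info} (c), we get $\iota(O_t\mid\Sigma_t,\cE)\geq3\ln n$ with probability $1-O(\eta)$.

Let $\cC=(u_i\cQ_i)_{i\leq M}$, which has entropy $O(n)$. By the chain rule, $\sum_{t\in S_j}I(O_t;\cC\mid\Sigma_t,\cE)=O(n)$ for each cell. Using Lemma \ref{lem:info} (c) again, we obtain for every cell $S_j\subset[1,(1-\theta)n]$
\begin{equation}\label{eq:hyp}
\frac1K\sum_{t\in S_j}\P\big(\iota(O_t\mid\Sigma_t,\cE,\cC)<2\ln n\big)=O(\eta).
\end{equation}

\medskip\noindent\emph{Step 3: extraction.} Fix such a cell, with first element $t_j$. Let $\cF_j$ be generated by $\Sigma_{t_j}$, $\cC$, the seeds of the earlier batches, and the restrictions of the $\pi_i$ to the complement of $S_j$. Given $\cF_j$, all the sorting permutations are known. The $\pi_i|_{S_j}$ are independent uniform orderings of known sets, and they are independent of $u$. So \eqref{eq:hyp} is the hypothesis of Lemma \ref{lem:extract} for $(x_i|_{S_j})_{i\leq M}$, averaged over $\cF_j$.

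Let $\mathcal Z$ be generated by the seeds of the current batch. These are independent of $(u,\cF_j)$, and their restrictions to $S_j$ are independent and uniform. Their restrictions to the other cells do not affect $y|_{S_j}$. Lemma \ref{lem:extract} and Jensen's inequality give
\begin{equation}
\E\,\W\big(\cL(y|_{S_j}\mid\cF_j,\mathcal Z),\Unif\big)=O(\sqrt\eta\,K).
\end{equation}
The restrictions of $y$ to the cells before $S_j$ are determined by $\cF_j$ and $\mathcal Z$, so we can sum these bounds by \eqref{eq:chain}. At most $\theta n+K=O(\eta n)$ points lie outside the cells considered. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is \eqref{eq:moore}. For the upper bound, let $\delta>0$ be arbitrary and take $\kappa\leq\delta$ from Theorem \ref{thm:small}. Let $L=(1+\delta)T/h$. By Theorem \ref{thm:approx}, with high probability half of $\kS_n$ is within distance $\kappa n/2$ of $B(L)$. So for one of the two signs, a quarter of $\kS_n$ is within distance $\kappa n/2$ of the elements of $B(L)$ of that sign. By \eqref{eq:conc}, all but $o(n!)$ permutations are within distance $\kappa n$ of these elements.

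If all generators are even, this sign is $+1$. Otherwise, multiplying by an odd generator gives the same statement for the other sign, with $B(L+1)$. In both cases, all but $o(|G|)$ elements $g\in G$ are within distance $\kappa n$ of some $w\in B(L+1)$ with $\sgn w=\sgn g$. On the event of Theorem \ref{thm:small} we have $|gw^{-1}|\leq\delta T$, and hence $|g|\leq L+1+\delta T$. This holds with probability at least $1-\delta-o(1)$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:diam}]
Let $\delta>0$ be small and $L_*=\lceil(1+\delta^2)T/h\rceil$. With high probability $|B(L_*)|>|G|/2$, so that $B(L_*)B(L_*)=G$. Together with \eqref{eq:moore}, this gives (a).

For (b), if $1\leq L\leq\delta T$ we use $|B(L_*)|\leq|B(L)|^{\lceil L_*/L\rceil}$. If $\delta T\leq L\leq T/h$ we use $|B(L_*)|\leq|B(L)|\,e^{h(L_*-L)+O(1)}$. In both cases $\ln|B(L)|\geq(1-O(\delta))hL$.
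\end{proof}

\end{document}
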